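\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\bg}{\bm{\gamma}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bD}{\bm{\Delta}}
\newcommand{\bS}{\bm{\Sigma}}
\newcommand{\ba}{\bm{a}}
\newcommand{\be}{\bm{e}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\mmse}{\mathsf{mmse}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Exact minimax limits of sparse linear regression\\ with Gaussian design}
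\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of a $k$-sparse vector of $\reals^p$, with no bound on its entries, from $n$ Gaussian linear measurements in noise of variance $\sigma^2$. The sharp constant in the minimax mean-square error is known when $n$ is much larger than $k\ln(p/k)$. We determine it in the two regimes where these quantities are comparable. When $k/p\to0$ the minimax risk is asymptotic to $\sigma^2((p/k)^{2k/n}-1)$. When $k,n,p$ are proportional it converges to the largest replica symmetric error among sparse scalar priors. The second formula extends to $\ell_q$ balls, and one estimator attains it on all these classes at once. Our main tool is the decoupling of perturbations of Barbier and Reeves, which we use to replace an arbitrary unbounded prior by a bounded discrete one.
\end{abstract}

\section{Introduction}

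High-dimensional linear regression is well understood when the signal has i.i.d.\ entries drawn from a known prior. The replica symmetric formula for the mutual information \cite{tanaka} is now a theorem \cite{RP,BMDK,BKMMZ}. For very sparse signals with prescribed nonzero values, all-or-nothing transitions have been located in several ranges of parameters \cite{RXZ,LBM}. Statistical theory, however, usually asks for guarantees that hold for \emph{every} sparse signal. In the Gaussian sequence model this minimax problem was solved with sharp constants long ago \cite{DJ}, and empirical Bayes rules attain these constants adaptively \cite{JZ}.

For regression, the order of the minimax risk was found in \cite{RWY,verzelen}. Verzelen \cite{verzelen} showed that it grows exponentially in $k\ln(p/k)/n$, with different constants in the exponents of the upper and lower bounds. The sharp value $2\sigma^2k\ln(p/k)/n$ is due to Su and Cand\`es \cite{SC} and to Guo, Ghosh, Weng and Maleki \cite{GGWM}, in the regime where $k/p$ and $k\ln(p/k)/n$ both vanish. When $k,n,p$ are proportional, exact worst-case errors are known for particular algorithms, namely the lasso \cite{DMM,DJMM,BayM} and approximate message passing \cite{DJM}. The noise sensitivity of the optimal decoder for a given prior is studied in \cite{WV}, and the minimax risk over all estimators is known for Euclidean spheres \cite{dicker}. To our knowledge, the minimax risk over sparse vectors has not been determined in any high-dimensional regime where $n$ is of order $k\ln(p/k)$.

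The obstacle is that a least favorable prior need not have independent entries, depends on the dimension, and may spread over arbitrarily many scales. The Bayesian formulas do not apply to it. We get around this with an idea that Barbier and Reeves \cite{BR} introduced to improve the adaptive interpolation method \cite{BM}. They compare two inference problems that differ by a weak perturbation. The gap between the two errors has a sign, and it is bounded by the derivative of the gap between the mutual informations along a \emph{second, scalar} perturbation. Averaging over the scalar makes the gap small, with no regularity needed in the first perturbation. Here the first perturbation will be side information tailored to the signal, and the scalar one will be the number of samples.

The paper makes two contributions:
\begin{itemize}
\item The exact asymptotic minimax risk of sparse regression when $n$ is of order $k\ln(p/k)$. It has a closed form for all $k=o(p)$. For proportional sparsity and for $\ell_q$ balls it is given by a single-letter variational formula.
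\item A version of the mismatch estimate of \cite{BR} for arbitrary priors and arbitrary side information, which reduces worst-case problems to bounded Bayesian ones.
\end{itemize}

\section{Linear regression in the worst case}

\subsection{Problem formulation}

An unknown $\bb\in\reals^p$ is observed through
\begin{equation}\label{model}
y_m=\ba_m^\intercal\bb+\sigma z_m,\qquad m=1,2,\dots,
\end{equation}
where the $\ba_m\sim\cN(0,{\rm I}_p)$ and $z_m\sim\cN(0,1)$ are independent, and $\sigma>0$ is fixed and known. Let $\cD_m\equiv(\ba_i,y_i)_{i\le m}$. In matrix form we write $\bY=\bA\bb+\sigma\bz$. The minimax risk on $\Theta\subset\reals^p$ is
\[
R_n(\Theta)\equiv\inf_{\hat\bb}\,\sup_{\bb\in\Theta}\E\|\hat\bb(\cD_n)-\bb\|^2,
\]
where the expectation is over the design and the noise. Limits are taken as $n\to\infty$, with $p$ and $k$ depending on $n$.

When $\bb$ is drawn from a prior $P$, independently of the design and noise, we write
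\[
\mmse_m=\mmse_m(P,\sigma^2)\equiv\E\|\bb-\E[\bb\mid\cD_m]\|^2,\qquad I_m\equiv I(\bb;\cD_m).
\]

\subsection{The replica symmetric error}

Let $\pi$ be a finitely supported law on $\reals$. For independent $X\sim\pi$ and $Z\sim\cN(0,1)$, let $I_\pi(r)\equiv I(X;\sqrt r X+Z)$. For $E\ge0$ define
\[
\Psi_\pi(E)\equiv\sup_{r\ge0}\Big\{I_\pi(r)-\frac{rE}2\Big\},\qquad
\Phi_\pi(E;\delta,\sigma^2)\equiv\Psi_\pi(E)+\frac\delta2\ln\Big(1+\frac E{\sigma^2}\Big).
\]
The potential $\Phi_\pi$ is continuous in $E$ and tends to infinity. Let $f_\pi(\delta,\sigma^2)$ be its minimum and $\cE_\pi(\delta,\sigma^2)$ its largest minimizer.

We use one result on the Bayesian problem. It is \cite[Theorem~1]{BKMMZ}, for the linear Gaussian channel and in its mutual information form: if $\sqrt p\,\bb$ has i.i.d.\ entries of law $\pi$ and $n/p\to\delta\in(0,\infty)$, then
\begin{equation}\label{RS}
I_n/p\to f_\pi(\delta,\sigma^2).
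\end{equation}
Evaluating each potential at the minimizer of the other shows that, for $\delta_0<\delta_1$,
\begin{equation}\label{slopes}
\ln\Big(1+\frac{\cE_\pi(\delta_1,\sigma^2)}{\sigma^2}\Big)\le2\,\frac{f_\pi(\delta_1,\sigma^2)-f_\pi(\delta_0,\sigma^2)}{\delta_1-\delta_0}\le\ln\Big(1+\frac{\cE_\pi(\delta_0,\sigma^2)}{\sigma^2}\Big).
\end{equation}

\subsection{Statement of main results}

Let $\Theta_k$ be the set of vectors with at most $k\ge1$ nonzero entries.

\begin{theorem}[Sublinear sparsity]\label{thmA}
If $k/p\to0$ and $2k\ln(p/k)/n\to\alpha\in(0,\infty)$, then
\[
\lim_{n\to\infty}R_n(\Theta_k)=\sigma^2(e^\alpha-1).
\]
\end{theorem}

In the proportional regime we treat more general classes, described by a cost function $c$:
\[
\Theta(c)\equiv\Big\{\bb\in\reals^p:\frac1p\sum_{i=1}^pc(\sqrt p\,\beta_i)\le1\Big\}.
\]

\begin{hypothesis}[Monotone cost]\label{hyp}
The function $c:\reals\to[0,\infty)$ is even and non-decreasing on $[0,\infty)$, with $c(0)=0$ and $\epsilon_c\equiv1/\sup c<1$.
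\end{hypothesis}

The cost $c(x)=\bm 1\{x\ne0\}/\epsilon$ gives the $\epsilon p$-sparse vectors, with $\epsilon_c=\epsilon$. The cost $c(x)=|x/\xi|^q$, with $q,\xi>0$, gives an $\ell_q$ ball, with $\epsilon_c=0$. Let $\cP_c$ be the set of finitely supported laws with $\int c\,d\pi\le1$, and let
\[
\cR_c(\delta,\sigma^2)\equiv\sup_{\pi\in\cP_c}\cE_\pi(\delta,\sigma^2).
\]

\begin{theorem}[Proportional regime]\label{thmB}
Let $n/p\to\delta\in(0,\infty)$. For every $c$ that satisfies hypothesis~\ref{hyp} and $\epsilon_c<\delta$,
\[
\lim_{n\to\infty}R_n(\Theta(c))=\cR_c(\delta,\sigma^2)<\infty.
\]
Moreover there is one sequence of estimators, not depending on $c$, whose maximal risk on $\Theta(c)$ has this limit for all such $c$.
\end{theorem}

No value of $(\delta,\sigma^2)$ is excluded, although the error $\cE_\pi$ of an individual prior can jump. For sparse vectors and $\delta<\epsilon$ the risk is infinite, since there are fewer equations than unknowns even when the support is given.

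The two theorems can be compared with the lasso. Its optimally tuned worst-case error over $\epsilon$-sparse priors is $\sigma^2M_1/(\delta-M_1)$ if $\delta>M_1$ and is infinite otherwise, where $M_1\sim2\epsilon\ln(1/\epsilon)$ is the minimax risk of soft thresholding \cite{DMM,BayM}. Take $\delta=2\epsilon\ln(1/\epsilon)/\alpha$ and let $\epsilon\to0$. This error tends to $\sigma^2\alpha/(1-\alpha)$ if $\alpha<1$, and to infinity otherwise. By a diagonal argument our theorems give $\cR_c\to\sigma^2(e^\alpha-1)$. So the sharp optimality of the lasso as $\alpha\to0$ is lost at every $\alpha>0$.

We now record three facts. The first explains why there are no exceptional parameters.

\begin{lemma}[Regularity of the formula]\label{lem:reg}
Under hypothesis~\ref{hyp}, if $\cR_c$ is finite on $(\epsilon_c,\infty)\times(0,\infty)$ then it is continuous there.
\end{lemma}
\begin{proof}
Let $E^*=\cE_\pi(\delta,\sigma^2)$, and suppose that $\delta'/(s+E)\le\delta/(\sigma^2+E)$ on $[0,E^*]$. Then $\Phi_\pi(\cdot\,;\delta',s)-\Phi_\pi(\cdot\,;\delta,\sigma^2)$ is non-increasing on this interval, so $\cE_\pi(\delta',s)\ge E^*$. In particular $\cR_c$ is monotone in each argument, hence locally bounded.

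Multiplying $X$ by $t\in(0,1]$ preserves $\cP_c$ and turns $\Psi_\pi(E)$ into $\Psi_\pi(E/t^2)$. Therefore $\cR_c(\delta,t^2s)\ge t^2\cR_c(\delta,s)$.

Now take $(\delta,\sigma^2)$ and $(\delta',\sigma'^2)$ in a neighborhood on which $\cR_c\le B$, and set $s=\max\{\sigma'^2,\ \sigma^2\delta'/\delta+(\delta'/\delta-1)_+B\}$. The two observations give
\[
\cR_c(\delta',\sigma'^2)\ge(\sigma'^2/s)\,\cR_c(\delta',s)\ge(\sigma'^2/s)\,\cR_c(\delta,\sigma^2).
\]
The factor $\sigma'^2/s$ tends to one as the two points approach each other, and their roles can be exchanged.
\end{proof}

The second evaluates the formula when samples are plentiful. Let $m_\pi(v)\equiv\E\,{\rm Var}(X\mid X+\sqrt vZ)$. For the sparse cost let $M(\epsilon)\equiv\sup_{\pi\in\cP_c}m_\pi(1)\le1$, the scalar minimax risk.

\begin{lemma}[Closed form]\label{lem:closed}
Let $c(x)=\bm1\{x\ne0\}/\epsilon$ and $\delta>M(\epsilon)$. Then
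\[
\cR_c(\delta,\sigma^2)\le E_0\equiv\frac{\sigma^2M(\epsilon)}{\delta-M(\epsilon)},
\]
with equality if $\delta>3$.
\end{lemma}
\begin{proof}
Let $E^*=\cE_\pi(\delta,\sigma^2)$ and $r^*=\delta/(\sigma^2+E^*)$. Bounding the logarithm by its tangent at $E^*$ shows that $E^*$ minimizes $\Psi_\pi(E)+r^*E/2$. This function is at least $I_\pi(r^*)$. As $I_\pi$ is concave with derivative $m_\pi(1/r)/2$, equality holds exactly at $E=m_\pi(1/r^*)$. Hence
\[
E^*=m_\pi\big((\sigma^2+E^*)/\delta\big).
\]
By scaling $m_\pi(v)\le M(\epsilon)v$, so $E^*\le E_0$.

Next, $m_\pi'(v)=v^{-2}\,\E[{\rm Var}(X\mid X+\sqrt vZ)^2]$ by \cite{GWSV}, and this is at most $\E Z^4=3$. Given $\tau>0$, choose $\pi\in\cP_c$ with $m_\pi((\sigma^2+E_0)/\delta)\ge E_0-\tau$. Then $E^*\ge E_0-\tau-3(E_0-E^*)/\delta$. If $\delta>3$, letting $\tau\to0$ gives equality.
\end{proof}

The value $E_0$ is what state evolution predicts for message passing with the scalar minimax denoiser, whose phase transition is at $\delta=M(\epsilon)$ \cite{DJM}. No estimator improves on it when $\delta>3$. It diverges at that transition, whereas $\cR_c$ stays finite for all $\delta>\epsilon$.

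The third fact is the classical minimax theorem, in the form we need.

\begin{lemma}[From priors to estimators]\label{lem:dual}
Let $0\in\Theta$ and $\ell:\Theta\to[0,\infty)$. Suppose $\mmse_n\le\E\,\ell(\bb)$ for every finitely supported prior on $\Theta$. Then some estimator has risk at most $\ell(\bb)$ at every $\bb\in\Theta$.
\end{lemma}
\begin{proof}
For finite $F$ with $0\in F\subset\Theta$ and for $\tau>0$, let $\mathcal K(F,\tau)$ be the set of estimators with risk at most $\ell+\tau$ on $F$. The vectors of $\reals^F$ that dominate the risk of some estimator form a convex set. If $\mathcal K(F,\tau)$ were empty, a separating hyperplane would give a prior on $F$ with $\mmse_n\ge\E\,\ell(\bb)+\tau$. So it is non-empty.

Let $P_0$ be the law of $\cD_n$ when $\bb=0$. The set $\mathcal K(F,\tau)$ is convex and bounded in $L^2(P_0)$. It is closed by Fatou's lemma, because all the laws of $\cD_n$ are equivalent. These sets are thus weakly compact and have the finite intersection property. Any element of their intersection is a suitable estimator.
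\end{proof}

\section{Decoupled perturbations for an arbitrary prior}

\subsection{Interpolating model}

We interpolate by revealing the samples of \eqref{model} one at a time. Let $\bmu_m$ and $\bS_m$ be the mean and covariance of $\bb$ given $\cD_m$. Let $\iota_m$ be the information density, that is, the logarithm of the density of the posterior with respect to the prior, evaluated at $\bb$. Thus $\E\,\iota_m=I_m$.

The following lemma relates the error to the growth of information along this path. Its ingredients, the decay of the posterior covariance and a conditional central limit theorem for the next sample, come from Reeves and Pfister \cite{RP}. We need a pathwise form, because for a general prior the error does not concentrate.

\begin{lemma}[Information and error]\label{lem:info}
Consider a sequence of priors with $\|\bb\|\le K$, where $K$ is fixed and $p$ is arbitrary. For all $m$,
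\begin{equation}\label{incr}
I_{m+1}-I_m\le\tfrac12\ln(1+\mmse_m/\sigma^2).
\end{equation}
Conversely, let $\kappa>0$ and $t\ge0$ be fixed, and let $0\le n_0\le(1-\kappa)n$. If $\iota_n-\iota_{n_0}\le(n-n_0)t/2+o_P(n)$, then
\[
\limsup_{n\to\infty}\mmse_n\le\sigma^2(e^t-1).
\]
\end{lemma}
\begin{proof}
By scaling take $\sigma=1$. Write $(\ba,z)$ for $(\ba_{m+1},z_{m+1})$, and set
\[
\be_m\equiv\bb-\bmu_m,\qquad r_m\equiv\|\be_m\|^2\le4K^2,\qquad v\equiv y_{m+1}-\ba^\intercal\bmu_m=\ba^\intercal\be_m+z.
\]
Then $I_{m+1}-I_m\le h(v)-h(z)$ and $\E v^2=1+\mmse_m$, which gives \eqref{incr}.

\emph{Decay of the covariance.} Given $\cD_m$, the estimator $\bmu_m+\lambda v\,\bS_m\ba$ has error
\[
\Tr\bS_m-2\lambda\Tr\bS_m^2+\lambda^2\big(\Tr\bS_m^2+\Tr\bS_m^2\Tr\bS_m+2\Tr\bS_m^3\big).
\]
Since $\Tr\bS_m\le K^2$, the choice $\lambda=1/(1+3K^2)$ gives $\mmse_m-\mmse_{m+1}\ge\lambda\,\E\Tr\bS_m^2$. Hence
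\begin{equation}\label{covsum}
\sum_{m\ge0}\E\Tr\bS_m^2\le K^2(1+3K^2).
\end{equation}

\emph{Sum rule.} Let $\phi_s$ be the $\cN(0,s)$ density. Let $g_{\ba}$ be the density of $v$ given $(\cD_m,\ba)$, and $g$ its density given $\cD_m$ only. Then $\iota_{m+1}-\iota_m=\ln\phi_1(z)-\ln g_{\ba}(v)$, that is,
\begin{equation}\label{sumrule}
\iota_{m+1}-\iota_m=\frac12\ln(1+r_m)+\frac12\Big(\frac{v^2}{1+r_m}-z^2\Big)-\ln\frac{g(v)}{\phi_{1+r_m}(v)}-\ln\frac{g_{\ba}(v)}{g(v)}.
\end{equation}
We sum over $n_0\le m<n$. Given $(\bb,\cD_m)$, the variable $v$ has density $\phi_{1+r_m}$. So the second terms are martingale differences with bounded variance, and their sum is $O_P(\sqrt n)$. The product of the ratios $g(v)/\phi_{1+r_m}(v)$ has mean one, so the third terms contribute at least $-O_P(1)$.

For the last term take $m$ uniform in $[n_0,n)$, so that $\E\Tr\bS_m^2\to0$ by \eqref{covsum}. Let $\be,\be'$ be independent copies of $\be_m$ given $\cD_m$. Gaussian integration gives
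\[
\E\!\int(g_{\ba}-g)^2=\E\big[\phi_{2+\|\be-\be'\|^2}(0)-\phi_{2+\|\be\|^2+\|\be'\|^2}(0)\big]\le\E|\be^\intercal\be'|\le(\E\Tr\bS_m^2)^{1/2}.
\]
By the Cauchy--Schwarz and Chebyshev inequalities, for every $T>0$,
\[
\E\!\int|g_{\ba}-g|\le\sqrt{2T}\,(\E\Tr\bS_m^2)^{1/4}+2(1+K^2)/T^2.
\]
So the left side vanishes. The probability that $|\ln(g_{\ba}(v)/g(v))|>\tau$ is at most $(1-e^{-\tau})^{-1}\E\int|g_{\ba}-g|$, so this logarithm tends to zero in probability. It is also bounded in $L^2$. Indeed both densities are at most one, and by Jensen's inequality
\[
-\ln g_{\ba}(v)\le\tfrac12\big(\ln2\pi+v^2+\ba^\intercal\bS_m\ba\big),\qquad-\ln g(v)\le\tfrac12\big(\ln2\pi+v^2+K^2\big).
\]
It therefore tends to zero in $L^1$, and \eqref{sumrule} yields
\begin{equation}\label{path}
\iota_n-\iota_{n_0}\ge\frac12\sum_{m=n_0}^{n-1}\ln(1+r_m)-o_P(n).
\end{equation}

\emph{Monotonicity along the path.} By \eqref{covsum} there is a deterministic $n'\in[n-\sqrt n,n)$ with $\E\Tr\bS_{n'}^2\to0$. For $m\le n'$,
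\[
r_m\ge r_{n'}-2|\be_{n'}^\intercal(\bmu_{n'}-\bmu_m)|,\qquad\E|\be_{n'}^\intercal(\bmu_{n'}-\bmu_m)|^2\le4K^2(\E\Tr\bS_{n'}^2)^{1/2}.
\]
So the right side of \eqref{path} is at least $\frac12(n-n_0)\ln(1+r_{n'})-o_P(n)$. The assumption gives $r_{n'}\le e^t-1+o_P(1)$. We conclude because $r_{n'}$ is bounded and $\mmse_n\le\E\,r_{n'}$.
\end{proof}

We apply the lemma to two kinds of priors.

\begin{lemma}[Discrete priors]\label{lem:discrete}
(i) Suppose $\|\bb\|\le K$ and $\bb$ takes at most $e^{nt/2+o(n)}$ values. Then $\limsup\mmse_n\le\sigma^2(e^t-1)$.

(ii) Suppose $\sqrt p\,\bb$ has i.i.d.\ entries with a fixed finitely supported law $\pi$, and $n/p\to\delta>\delta_0>0$. Then $\limsup\mmse_n\le\cE_\pi(\delta_0,\sigma^2)$.
\end{lemma}
\begin{proof}
(i) We have $\iota_n\le\ln(1/P(\bb))$, and $\E[1/P(\bb)]$ is the size of the support. By Markov's inequality, lemma~\ref{lem:info} applies with $n_0=0$.

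(ii) Take $\sigma=1$ and $m\le n$. With $\bA$ the matrix of the first $m$ rows,
\[
\iota_m=-\ln\int dP(\bb')\exp\Big(-\tfrac12\|\bA(\bb-\bb')\|^2-\bz^\intercal\bA(\bb-\bb')\Big).
\]
The gradient in $(\bA,\bz)$ has norm $O(\|\bA\|_{\rm op}+\|\bz\|)$. By the Gaussian Poincar\'e inequality, ${\rm Var}(\iota_m\mid\bb)=O(n)$. The same formula defines $\E[\iota_m\mid\bb]$ on a fixed ball containing the support. There it is $O(n)$-Lipschitz and invariant under permutations of the entries. Two independent draws of $\bb$ are at expected distance $o(1)$ after sorting. Hence $\iota_m=I_m+o_P(n)$. By \eqref{RS} and \eqref{slopes}, lemma~\ref{lem:info} applies with $n_0=\lfloor\delta_0p\rfloor$ and $t=\ln(1+\cE_\pi(\delta_0,1))$.
\end{proof}

\subsection{Mismatch caused by side information}

We now compare the interpolation path with a second one, on which the statistician also knows a variable $W$. The next statement is our counterpart of \cite[Proposition~III.2]{BR}. A similar telescoping appears in the pinning lemma \cite{montanari}.

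\begin{proposition}[Paths mismatch]\label{prop:mis}
Let $N<n$, and suppose that $(\ba_m,z_m)_{m>N}$ is independent of $(\bb,W,\cD_N)$. Suppose that some function $\bm b$ of $\cD_N$ has $\E\|\bb-\bm b\|^4\le B^2$. Then, with $C$ depending only on $B$ and $\sigma$,
\[
\mmse_n\le\E\|\bb-\E[\bb\mid\cD_N,W]\|^2+C\Big(\frac{I(\bb;W\mid\cD_N)}{n-N}\Big)^{1/2}.
\]
\end{proposition}
\begin{proof}
By the chain rule and data processing,
\[
\sum_{m=N}^{n-1}I(W;\ba_{m+1},y_{m+1}\mid\cD_m)=I(W;\cD_n\mid\cD_N)\le I(W;\bb\mid\cD_N).
\]
Fix an $m$ whose term is at most the average, and call that term $J$. Let $\bD\equiv\E[\bb\mid\cD_m,W]-\bmu_m$. Errors decrease along both paths, so by orthogonality
\[
\mmse_n\le\mmse_m\le\E\|\bb-\E[\bb\mid\cD_N,W]\|^2+\E\|\bD\|^2.
\]

Let $\mathbb P$ be the law of $(\cD_m,W,\ba_{m+1},y_{m+1})$. Let $\mathbb P'$ be the law obtained when the new sample is generated from a posterior draw $\bb'$, independent of $W$ given $\cD_m$. Then $J$ is the relative entropy of $\mathbb P$ with respect to $\mathbb P'$. The statistic
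\[
G\equiv(\ba_{m+1}^\intercal\bD)(y_{m+1}-\ba_{m+1}^\intercal\bmu_m)
\]
has mean $\E\|\bD\|^2$ under $\mathbb P$ and mean zero under $\mathbb P'$. Its second moment under $\mathbb P$ is at most $\E[\|\bD\|^2(\sigma^2+3\|\bb-\bmu_m\|^2)]$, and the same holds under $\mathbb P'$ with $\bb'$ in place of $\bb$. Both are bounded, since Jensen's inequality gives $\E\|\bD\|^4\le\E\|\bb-\bmu_m\|^4\le16B^2$. Finally, by Cauchy--Schwarz,
\[
(\E\|\bD\|^2)^2\le2\big(\E_{\mathbb P}G^2+\E_{\mathbb P'}G^2\big)\int\big(\sqrt{d\mathbb P}-\sqrt{d\mathbb P'}\big)^2,
\]
and the last integral is at most $J$.
\end{proof}

\subsection{Reduction to bounded discrete priors}

All our classes are contained in sets of the form
\[
\cT(k,M)\equiv\{\bb_1+\bb_2:\ \bb_1\in\Theta_k,\ \|\bb_2\|\le M\}.
\]
On such a set, least squares gives a crude estimator with bounded error.

\begin{lemma}[Pilot estimator]\label{lem:pilot}
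Fix $M,\kappa,C_0>0$. Suppose $1\le k\le\min\{p,(1-\kappa)N\}$ and $k\ln(ep/k)\le C_0N$. With $N$ samples, let $\bm b$ minimize $\|\bY-\bA\bm b\|$ over $\Theta_k$. There is $B=B(M,\kappa,C_0,\sigma)$ such that, for $N$ large, $\E\|\bm b-\bb\|^4\le B^2$ for all $\bb\in\cT(k,M)$.
\end{lemma}
\begin{proof}
Let $\bm\xi\equiv\bA\bb_2+\sigma\bz$. By optimality, $\|\bA(\bm b-\bb_1)\|\le2\|\bm\xi\|$. For $|S|=k$, let $s_S$ be the smallest singular value of $\bA$ on the span of $\bb_1$ and the coordinate vectors indexed by $S$. Then
\[
\|\bm b-\bb_1\|^2\le4\,\frac{\|\bm\xi\|^2}N\,\max_S\frac N{s_S^2}.
\]
The factor $\|\bm\xi\|^2/N$ is bounded in $L^4$, so it suffices to bound the maximum in $L^4$.

On each span, $\bA$ is an $N\times d$ standard Gaussian matrix $\bm G$ with $d\le k+1$. Let $\bm v$ be its bottom right singular vector, and $\bm\theta$ an independent uniform unit vector. The variable $\bm\theta^\intercal(\bm G^\intercal\bm G)^{-1}\bm\theta$ has the law of $1/\chi^2_{N-d+1}$ and is at least $(\bm\theta^\intercal\bm v)^2/s_S^2$. Taking moments of order $j=\lfloor\kappa N/4\rfloor$,
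\[
\E\,s_S^{-2j}\,\prod_{i=0}^{j-1}\frac{2i+1}{d+2i}\le\prod_{i=1}^j\frac1{N-d+1-2i}\le\Big(\frac2{\kappa N}\Big)^j.
\]
The product on the left is at least $(j/(2eN))^j$. So $\E(N/s_S^2)^j\le C^j$ with $C=C(\kappa)$. There are at most $e^{C_0N}$ sets $S$. The $L^j$ norm of the maximum is therefore at most $Ce^{C_0N/j}$, which is bounded.
\end{proof}

The side information will contain a coarse quantization of the signal. Let $L\ge3$ and $w\equiv L/\sqrt k$, and let $u$ be uniform on $[0,1]$ and independent of everything else. Place thresholds at $\pm(j+u)w$ for $j=1,2,\dots$ For $t\in\reals$, let $J(t)\in\mathbb Z$ be the signed number of thresholds met when going from $0$ to $t$. Let $Q(t)$ be the last one met, or $0$ if there is none. Applying $Q$ entrywise, define the \emph{folded signal}
\begin{equation}\label{fold}
\bg\equiv\bb-Q(\bb),\qquad\text{so that}\qquad|\gamma_i|\le\min\{|\beta_i|,\,2L/\sqrt k\}.
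\end{equation}
The next proposition says that estimating $\bb$ is no harder than estimating any good approximation of $\bg$, from slightly fewer and slightly noisier samples.

\begin{proposition}[Reduction]\label{prop:red}
Fix $M,C_0>0$ and $0<2\eta<\kappa<1$. Suppose $1\le k\le\min\{p,(1-\kappa)n\}$ and $k\ln(ep/k)\le C_0n$, and let $N\equiv\lfloor(1-\eta)n\rfloor$. There are $L,\rho>0$, depending only on these constants and $\sigma$, such that the following holds for $n$ large.

Let $\bb$ have any finitely supported prior on $\cT(k,M)$. Let a vector $\tilde\bb$ and a discrete label $\Lambda$ be generated from $(\bb,u)$, independently of the design and noise, with $\E\|\tilde\bb-\bg\|^2\le\rho^2$ and $H(\Lambda)\le\rho^2n$. Let $\tilde P_\Lambda$ be the law of $\tilde\bb$ given $\Lambda$. Then
\[
\mmse_n\le\E\mmse_N(\tilde P_\Lambda,\sigma^2+\eta)+\eta.
\]
\end{proposition}
\begin{proof}
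Here $\bA,\bY,\bz$ refer to the first $N$ samples. Lemma~\ref{lem:pilot}, with adjusted constants, provides $\bm b$ and $B$, and $B$ does not depend on $L$ or $\rho$. With a new standard Gaussian vector $\bz'$, define
\[
\bm V\equiv\bA(\tilde\bb-\bg)+\sqrt\eta\,\bz',\qquad W\equiv\big(u,Q(\bb),\Lambda,\bm V\big).
\]

\emph{The side information has small rate.} Given $(\cD_N,u)$, the vector $Q(\bb)$ is determined by $\bm D\equiv J(\bb)-J(\bm b)\in\mathbb Z^p$. The thresholds have intensity at most $1/w$, so the average of $|D_i|$ over $u$ is at most $|\beta_i-b_i|/w$. Moreover $D_i=0$ unless $|\beta_i|\ge w$ or $b_i\ne0$. If $L\ge M$ this leaves at most $3k$ indices, and they do not depend on $u$. By Cauchy--Schwarz,
\[
\E\|\bm D\|_1\le\sqrt{3B}\,k/L.
\]
We bound $H(\bm D)$ by the cross-entropy with respect to the product law whose marginals give mass $\tau^{|j|}(1-\tau)/(1+\tau)$ to $j\in\mathbb Z$, where $\tau=k/(Lp)$. This gives
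\[
H(\bm D)\le\frac{\sqrt{3B}\,k}L\ln\frac{Lp}k+\frac{4k}L\le C'n\,\frac{\ln L}L,
\]
with $C'=C'(B,C_0)$. The information carried by $\bm V$ is at most its mean relative entropy to $\cN(0,\eta{\rm I}_N)$, which is $\E\|\bA(\tilde\bb-\bg)\|^2/(2\eta)$. The variable $u$ alone carries none. Hence
\begin{equation}\label{rate}
\frac1nI(\bb;W\mid\cD_N)\le C'\frac{\ln L}L+\rho^2+\frac{\rho^2}{2\eta}.
\end{equation}

\emph{The side information changes the prior.} From $(\cD_N,W)$ one can compute
\[
\tilde\bY\equiv\bY-\bA Q(\bb)+\bm V=\bA\tilde\bb+\sigma\bz+\sqrt\eta\,\bz'.
\]
Given $\Lambda$, this is model \eqref{model} with prior $\tilde P_\Lambda$ and noise variance $\sigma^2+\eta$. Set
\[
e_W\equiv\E\|\bb-\E[\bb\mid\cD_N,W]\|^2,\qquad\tilde e\equiv\E\mmse_N(\tilde P_\Lambda,\sigma^2+\eta).
\]
The estimator $Q(\bb)+\E[\tilde\bb\mid\bA,\tilde\bY,\Lambda]$ shows that $\sqrt{e_W}\le\sqrt{\tilde e}+\rho$. Since $e_W\le B$, it follows that $e_W\le\tilde e+2\rho\sqrt B$.

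Now apply proposition~\ref{prop:mis}, using \eqref{rate} and $n-N\ge\eta n$. For $L$ large and $\rho$ small, the additional terms sum to at most $\eta$.
\end{proof}

\section{Asymptotic minimax risk}

We now prove theorems~\ref{thmA} and~\ref{thmB}.

\subsection{Upper bound on the risk}

\emph{Sublinear sparsity.} Here $k=o(n)$, because $\ln(p/k)\to\infty$. So proposition~\ref{prop:red} applies for every small $\eta$. Take any finitely supported prior on $\Theta_k$. By \eqref{fold}, $\bg$ is $k$-sparse and $\|\bg\|\le2L$. Let $\Lambda$ be constant, and obtain $\tilde\bb$ by rounding the entries of $\bg$ towards zero to multiples of $\rho/\sqrt k$. Then $\|\tilde\bb-\bg\|\le\rho$, and $\tilde\bb$ takes at most
\[
\binom pk(4L/\rho+1)^k=e^{n\alpha/2+o(n)}
\]
values. Lemma~\ref{lem:discrete}(i) holds along every sequence of such priors, hence uniformly over them. With lemma~\ref{lem:dual} we get
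\[
\limsup_{n\to\infty}R_n(\Theta_k)\le(\sigma^2+\eta)\big(e^{\alpha/(1-\eta)}-1\big)+\eta.
\]
Letting $\eta\to0$ gives the upper bound in theorem~\ref{thmA}.

\emph{Proportional regime.} Fix an integer $j\ge2$. We apply proposition~\ref{prop:red} with
\[
k=\lfloor(1-1/j)\min\{p,n\}\rfloor,\qquad M=j,\qquad\kappa=1/j,\qquad\eta=1/(4j).
\]
Take first an exchangeable, finitely supported prior on $\cT(k,j)$.

By \eqref{fold}, the entries of $\sqrt p\,\bg$ are bounded independently of $n$. Round them towards zero to multiples of $\rho/3$ and form their empirical law. Then round the mass of each nonzero atom down to a multiple of a small constant, and move the excess to $0$. We choose the constant so that this last step moves the law by at most $\rho/3$ in quadratic Wasserstein distance. Call the result $\pi=\pi(\bb,u)$ and set $\Lambda=\pi$. It belongs to a finite list that does not depend on $n$. Every step decreases absolute values, so for each $c$ satisfying hypothesis~\ref{hyp},
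\begin{equation}\label{stay}
\bb\in\Theta(c)\quad\Longrightarrow\quad\pi(\bb,u)\in\cP_c.
\end{equation}

Draw $p$ fresh i.i.d.\ points from $\pi$. Assign them to the coordinates in the order of the entries of $\bg$, breaking ties uniformly at random, and call the resulting vector $\sqrt p\,\tilde\bb$. Then $\|\tilde\bb-\bg\|$ is the Wasserstein distance between the empirical laws of $\sqrt p\,\tilde\bb$ and $\sqrt p\,\bg$. So $\E\|\tilde\bb-\bg\|^2\le\rho^2$ for $n$ large. Given $\Lambda$, the vector $\sqrt p\,\tilde\bb$ is exchangeable and has the order statistics of an i.i.d.\ sample. It is therefore i.i.d.\ with law $\pi$.

Proposition~\ref{prop:red}, together with lemma~\ref{lem:discrete}(ii) for each law in the list, now gives for $n$ large and uniformly in the prior
\[
\mmse_n\le\E\,\ell_j(\bb),\qquad\ell_j(\bb)\equiv\E_u\,\cE_{\pi(\bb,u)}\big((1-2\eta)\delta,\sigma^2+\eta\big)+2\eta.
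\]
Exchangeability can be dropped. Indeed, symmetrizing a prior does not change $\E\,\ell_j(\bb)$, and it does not decrease $\mmse_n$, which is concave in the prior and invariant under permutations. By lemma~\ref{lem:dual}, for $n$ larger than some $n_j$ there is an estimator $\hat\bb_{n,j}$ with risk at most $\ell_j$ on all of $\cT(k,j)$.

Let $j=j(n)\to\infty$ slowly enough that $n\ge n_{j(n)}$, and set $\hat\bb_n\equiv\hat\bb_{n,j(n)}$. This estimator does not involve $c$. If $\bb\in\Theta(c)$, at most $p/c(j)$ of its entries exceed $j/\sqrt p$ in absolute value. Since $1/c(j)\to\epsilon_c<\min\{1,\delta\}$, we have $\Theta(c)\subset\cT(k,j)$ for $n$ large. By \eqref{stay}, with $\eta_n=1/(4j(n))\to0$,
\begin{equation}\label{upper}
\sup_{\bb\in\Theta(c)}\E\|\hat\bb_n-\bb\|^2\le\cR_c\big((1-2\eta_n)\delta,\sigma^2+\eta_n\big)+2\eta_n.
\end{equation}

\subsection{Lower bound on the risk}

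\emph{Sublinear sparsity.} We combine a first-moment bound of the type used in \cite{ScC} with an area argument as in \cite{RXZ}. We give the details because we need every $k=o(p)$ and every signal strength.

By scaling take $\sigma=1$. Fix $0<s<e^\alpha-1$, and let $\bb=\sqrt{s/k}\,\bm1_S$ with $S$ uniform among the sets of size $k$. Consider
\[
N\equiv\Big\lceil\frac{2k\ln(p/k)}{\ln(1+s)}\Big\rceil
\]
samples, and note that $N/n\to\alpha/\ln(1+s)>1$. If $\mathcal L(S')$ is the likelihood of the support $S'$, then $H(S\mid\cD_N)=\E\ln\sum_{S'}\mathcal L(S')/\mathcal L(S)$.

Condition on $S$, on $\bz$ and on the columns of $\bA$ indexed by $S$. If $S'\cap S=T$ and $i=k-|T|$, the conditional mean of $\mathcal L(S')/\mathcal L(S)$ is
\[
\Big(1+\frac{si}k\Big)^{-N/2}\exp\Big(\frac{\|\bz\|^2-\|\bm\xi_T\|^2}2\Big),\qquad\bm\xi_T\equiv\frac{\bY-\sqrt{s/k}\,\bA\bm1_T}{\sqrt{1+si/k}}.
\]
The number of such $S'$ is at most $\binom pi\le e^k(p/k)^i$. By concavity of the logarithm, $\frac N2\ln(1+si/k)\ge i\ln(p/k)$. There are $2^k$ sets $T$, so Jensen's inequality gives
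\[
H(S\mid\cD_N)\le2k+\tfrac12\,\E\max_{T\subset S}\big(N-\|\bm\xi_T\|^2\big)\le2k+\sqrt{Nk}=o(n).
\]
The second inequality holds because each $\bm\xi_T$ is standard Gaussian, so that $\E\,e^{\lambda(N-\|\bm\xi_T\|^2)}\le e^{N\lambda^2}$ for $\lambda\ge0$.

It follows that $I_N\ge\ln\binom pk-o(n)\ge\frac N2\ln(1+s)-o(n)$. On the other hand, \eqref{incr} gives
\[
I_N\le\frac n2\ln(1+s)+\frac{N-n}2\ln(1+\mmse_n).
\]
Hence $\liminf R_n(\Theta_k)\ge\liminf\mmse_n\ge s$. Letting $s\uparrow e^\alpha-1$ ends the proof of theorem~\ref{thmA}.\hfill$\blacksquare$

\emph{Proportional regime.} Fix $\pi\in\cP_c$, $\delta_1>\delta$ and $t\in(0,1)$. Let $\pi_t$ be the law of $X\sim\pi$ after it is set to zero with probability $t$. Let $\sqrt p\,\bb$ have i.i.d.\ entries of law $\pi_t$. Since $\int c\,d\pi_t<1$, we have $\bb\in\Theta(c)$ with probability tending to one. The prior is supported in a fixed ball, on which any estimator can be projected. Therefore $\mmse_n\le R_n(\Theta(c))+o(1)$. Summing \eqref{incr} from $n$ to $\delta_1p$ and using \eqref{RS},
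\[
2\,\frac{f_{\pi_t}(\delta_1,\sigma^2)-f_{\pi_t}(\delta,\sigma^2)}{\delta_1-\delta}\le\ln\Big(1+\frac{\liminf R_n(\Theta(c))}{\sigma^2}\Big).
\]
By the chain rule, $I_{\pi_t}(r)-(1-t)I_\pi(r)$ lies between $0$ and the binary entropy of $t$. Since $I_\pi\le H(\pi)$, we get $I_{\pi_t}\to I_\pi$ uniformly as $t\to0$, and so $f_{\pi_t}\to f_\pi$. Using \eqref{slopes} and taking the supremum over $\pi$,
\begin{equation}\label{lower}
\cR_c(\delta_1,\sigma^2)\le\liminf_{n\to\infty}R_n(\Theta(c))\qquad\text{for all }\delta_1>\delta.
\end{equation}

Whenever $\delta>\epsilon_c$, the right side is finite by lemma~\ref{lem:pilot}, because $\Theta(c)\subset\cT(k,j)$ for a fixed large $j$ and the corresponding $k$ above. So $\cR_c$ is finite on $(\epsilon_c,\infty)\times(0,\infty)$, and it is continuous there by lemma~\ref{lem:reg}. The bounds \eqref{upper} and \eqref{lower} then match, which ends the proof of theorem~\ref{thmB}.\hfill$\blacksquare$

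\section{Conclusion and perspectives}

We determined the minimax risk of sparse linear regression when the sample size is of order $k\ln(p/k)$, for sublinear as well as proportional sparsity. In the proportional regime the hardest signals are asymptotically i.i.d., and adapting to the class costs nothing. The step that makes both results possible is the separation of two perturbations, taken from \cite{BR}. Since only the number of samples is averaged over, the side information is free to fold, round and resample the signal.

Several questions remain. Our estimators come from a duality argument, use the value of $\sigma$, and are not claimed to be efficiently computable. It would be interesting to know whether any polynomial-time method can approach $\sigma^2(e^\alpha-1)$. We have not identified the least favorable scalar priors for $\delta\le3$, nor the exact range of equality in lemma~\ref{lem:closed}. Finally, the proof uses independent isotropic Gaussian rows. Correlated or rotationally invariant designs \cite{LFSW} would require further arguments.

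\end{document}
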